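\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{Remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{Quantization by empirical measures:\\ when does the high resolution formula hold?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the averaged $p$th Wasserstein distance between a probability measure $\mu$ on $\R^d$, $d\ge3$, and the empirical measure of $N$ independent samples. For every norm, every $p\ge1$ and every $\mu$, we give a necessary and sufficient condition for the \emph{high resolution formula} to hold as a limit. For absolutely continuous $\mu$ it follows that the order determines the constant: if the error is $\cO(N^{-1/d})$ for one exponent, then the formula holds for all smaller exponents. For densities $f$ on a Lipschitz domain with $f\in L^a$ and $1/f\in L^s$, we prove the formula when $p/a+(2p-d)/s\le d$, and we show that this range is optimal.
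\end{abstract}

\section{Introduction}\label{sec1}

A simple way to replace a probability measure $\mu$ on $\R^d$ by a measure with $N$ atoms is to draw $N$ independent samples and to give each the weight $1/N$. No optimisation is needed, and for $d\ge3$ the error in the $p$th Wasserstein metric is often of the same order $N^{-1/d}$ as that of an optimal quantizer. A high resolution formula expresses the constant in front of $N^{-1/d}$ through the density $f$ of the absolutely continuous part of $\mu$.

Dereich, Scheutzow and Schottstedt \cite[Theorem 2]{DSS13} bounded the upper and the lower limit of the rescaled error by two multiples of $(\int f^{1-p/d})^{1/p}$, and conjectured that these multiples are equal. They assume $p<d/2$, a moment of order greater than $dp/(d-p)$ and, unless $p=1$, Riemann integrability of $f$. Barthe and Bordenave \cite{BB13} obtained similar bounds for bipartite matching, also for $p<d/2$.

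For larger $p$ the geometry of $\mu$ matters. A gap in the support already destroys the order $N^{-1/d}$ when $p>d/2$, see \cite{FG15}. The known results for $p\ge d/2$ concern regular densities. Goldman and Trevisan \cite{GT21} proved convergence for the uniform distribution on a cube. Upper and lower bounds are available for H\"older continuous densities bounded away from zero on smooth connected domains (see \cite{AGT22} for the method and \cite[Theorem 1.1]{HW26} for the statement), and for radial densities $e^{-V}$ with $V$ of power growth \cite{CGPT24}. These bounds again involve two constants, which are known to agree for the Euclidean norm and $p=2$. Huesmann and Wachtel \cite{HW26}, to whom we refer for this case, identified the lower constant with the cost of the stationary transport of \cite{HS13} and left the equality for general $p$ open.

In this article we determine, for all $p\ge1$, the measures for which the formula holds as a limit. The error consists of a transport within small cubes, which produces the formula, and of the cost of balancing the masses of these cubes. In the works above, the second part is estimated from assumptions on $p$ or $f$. We estimate it from a transport for a \emph{smaller sample}. Roughly speaking, the fluctuations of $N$ points are $\sqrt\alpha$ times those of $\alpha N$ points. If the latter can be balanced by displacements of size $(\alpha N)^{-1/d}$, then the former need only displacements of size $\alpha^{1/2-1/d}N^{-1/d}$, which is negligible for small $\alpha$. This argument requires no regularity of $\mu$.

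The rest of Section~\ref{sec1} contains the statements and a comparison lemma. Section~\ref{sec_dual} relates the Wasserstein metric to a convex functional of signed measures. Section~\ref{sec_uni} shows that boundary conditions do not affect the constant of the uniform measure. Theorem~\ref{thm1} is proved in Section~\ref{sec_hrf} and Theorem~\ref{thm2} in Section~\ref{sec_dom}.

\subsection{Notation}

Throughout, $d\ge3$, $p\in[1,\infty)$, and $\|\cdot\|$ is an arbitrary norm on $\R^d$. We write $|\cdot|$ for the Euclidean norm, $\lambda$ for Lebesgue measure and $\mu(\phi)$ for $\int\phi\,\dd\mu$. The uniform distribution on $A$ is $\cU(A)$, and $\cU=\cU(B)$ with $B=[0,1]^d$. For finite measures of equal mass, $\cM(\mu,\nu)$ is the set of \emph{transports}, that is, of measures on $\R^d\times\R^d$ with marginals $\mu$ and $\nu$, and
\[
\rho_p^p(\mu,\nu)=\inf_{\xi\in\cM(\mu,\nu)}\int\|x-y\|^p\,\xi(\dd x,\dd y).
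\]
Given a probability measure $\mu$ and independent $\mu$-distributed $X_1,X_2,\dots$, we set
\[
\hat\mu_N=\frac1N\sum_{i=1}^N\delta_{X_i},\qquad V_{N,p}(\mu)=\E[\rho_p^p(\mu,\hat\mu_N)]^{1/p}.
\]
Let $\mu=\mu_a+\mu_s$ be the Lebesgue decomposition, $f$ the density of $\mu_a$, and $Z$ a Borel set with $\lambda(Z)=\mu_s(Z^c)=0$. Put
\[
I_p(\mu)=\int_{\{f>0\}}f^{1-p/d}\,\dd x,\qquad \kappa_p=\lim_{N\to\infty}N^{1/d}\,V_{N,p}(\cU)\in(0,\infty).
\]
This limit exists by \cite{DSS13} for $p<d/2$ and by \cite{GT21} for the Euclidean norm. Our proof gives its existence in all cases. We say that $\mu$ \emph{satisfies the high resolution formula} at the exponent $p$ if
\begin{equation}\label{HR}
\lim_{N\to\infty}N^{1/d}\,V_{N,p}(\mu)=\kappa_p\,I_p(\mu)^{1/p}<\infty.
\end{equation}

\begin{Definition}
A \emph{transport sequence} for $\mu$ is a sequence $\xi_N\in\cM(\mu,\hat\mu_N)$ with $\xi_N$ depending measurably on $X_1,\dots,X_N$. It is \emph{$p$-local} if
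\[
\omega(K):=\limsup_{N\to\infty}N^{p/d}\,\E\int_{\{x\in Z\}\cup\{\|x-y\|>KN^{-1/d}\}}\|x-y\|^p\,\dd\xi_N
\]
tends to zero as $K\to\infty$.
\end{Definition}

For absolutely continuous $\mu$, this says that the rescaled costs $N^{p/d}\|x-y\|^p$ are asymptotically uniformly integrable. The transports need not be close to optimal.

\subsection{Main results}

\begin{Theorem}\label{thm1}
Let $p\ge1$ and let $\mu$ be any probability measure on $\R^d$.
\begin{itemize}
\item[(i)] One has $\liminf_{N\to\infty}N^{1/d}\,V_{N,p}(\mu)\ge\kappa_p\,I_p(\mu)^{1/p}$.
\item[(ii)] The high resolution formula \eqref{HR} holds if and only if $\mu$ has a $p$-local transport sequence.
\item[(iii)] If $\mu$ is absolutely continuous and $V_{N,q}(\mu)=\cO(N^{-1/d})$ for some $q>p$, then \eqref{HR} holds.
\end{itemize}
\end{Theorem}

Thus every absolutely continuous $\mu$ has a threshold $p^*\in[1,\infty]$ such that \eqref{HR} holds for $p<p^*$, while $N^{1/d}V_{N,p}(\mu)$ is unbounded for $p>p^*$.

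\begin{Remark}
\begin{itemize}
\item One cannot take $q=p$ in (iii). Let $p=d/2$ and let $\mu$ be uniform on two disjoint closed cubes. Then $V_{N,p}(\mu)^p=\cO(N^{-1/2})$. But every transport moves an expected mass of at least $cN^{-1/2}$ across the gap, so \eqref{HR} fails by (ii).

\item Absolute continuity cannot be dropped in (iii). By \cite{Ass83} there is a curve $T:[0,1]\to\R^d$ with $\|T(t)-T(t')\|\asymp|t-t'|^{2/d}$. The image $\mu$ of Lebesgue measure under $T$ is singular, so $I_p(\mu)=0$. For $p\ge d/2$, the one-dimensional rate at the exponent $2p/d$ (see \cite{BL19}) gives $V_{N,p}(\mu)\asymp N^{-1/d}$.

\item The theorem contains the limit conjectured in \cite{DSS13}, without Riemann integrability. Let $p<d/2$ and let $\mu$ have a moment of order greater than $dp/(d-p)$. Both assumptions persist for some $q>p$. First adjust the total masses of $\mu_a$ and $\mu_s$ to the sample, which involves an expected mass and $q$-cost $\cO(N^{-1/2})$. Then transport each part optimally. By \cite[Theorems 1 and 2]{DSS13}, the $q$-costs are $\cO(N^{-q/d})$ and $o(N^{-q/d})$, respectively. So the concatenated transports are $p$-local.

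\item By (ii), the validity of \eqref{HR} is independent of the norm and invariant under bi-Lipschitz maps. By (iii), it holds for all $p<d$ if $\mu$ is an absolutely continuous Lipschitz image of a Gaussian measure, since the Gaussian has order $N^{-1/d}$ in this range \cite{LZ21,CGPT24}. By \cite{Caf00}, this includes all strongly log-concave densities.
\end{itemize}
\end{Remark}

We have no explicit expression for $p^*$ in terms of a general $f$. On a bounded domain, however, we can decide exactly which integrability assumptions on $f$ and $1/f$ imply the formula, endpoints included.

\begin{Theorem}\label{thm2}
Let $\Omega$ be the closure of a bounded connected Lipschitz domain, and let $p\ge1$, $a\in[1,\infty]$ and $s\in(0,\infty]$.
\begin{itemize}
\item[(i)] Suppose that
\begin{equation}\label{range}
\frac pa+\frac{2p-d}{s}\le d.
\end{equation}
Then \eqref{HR} holds for every probability density $f$ on $\Omega$ with $f\in L^a(\Omega)$ and $1/f\in L^s(\Omega)$. If $a=1$ and $p<d$, then $\mu$ may in addition have an arbitrary singular part on $\Omega$.
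\item[(ii)] If \eqref{range} fails, there is a probability density $f$ on $\Omega$ with $f\in L^a(\Omega)$ and $1/f\in L^s(\Omega)$ for which $N^{1/d}V_{N,p}(\mu)$ is unbounded.
\end{itemize}
\end{Theorem}

\begin{Remark}
A measurable density between two positive constants satisfies \eqref{HR} for all $p$. For $d/2<p<d$ it suffices that $\int_\Omega f^{-(2p-d)/(d-p)}\,\dd x<\infty$. For the quadratic cost in $\R^3$, this is integrability of $1/f$. By (ii), the condition $I_p(\mu)<\infty$ considered in \cite{CGPT24} is not sufficient for $p>d/2$, even for bounded positive densities on a cube.
\end{Remark}

\subsection{Preliminaries}

Unless stated otherwise, $c$ and $C$ are positive constants depending only on $d$, $p$ and the norm, and $\asymp$ denotes equality up to constant factors. We freely use the triangle inequality for $\rho_p$ and the subadditivity $\rho_p^p(\sum\mu_k,\sum\nu_k)\le\sum\rho_p^p(\mu_k,\nu_k)$. We need two known estimates. By \cite{GT21} and the equivalence of norms,
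\begin{equation}\label{order}
V_{N,p}(\cU)\asymp N^{-1/d}\qquad\text{for every }p\ge1.
\end{equation}
By \cite[Proposition 1]{DSS13} with exponent $1$, every probability measure $\mu$ on $[0,1)^d$ satisfies
\begin{equation}\label{crude}
V_{N,p}(\mu)^p\le C\,V_{N,1}(\mu)\le CN^{-1/d}.
\end{equation}

The next lemma compares samples of different sizes. Its last step is the classical comparison principle \cite[Lemma 4.6]{LT91}.

\begin{Lemma}\label{compare}
Let $F\ge0$ be an even convex function on a finite-dimensional vector space, with $F(tx)\le t^pF(x)$ for $t\ge1$. Let $e_1+\dots+e_m=0$ and $S_n=\sum_{i=1}^ne_{J_i}$, where the $J_i$ are independent and uniform on $\{1,\dots,m\}$. Then
\[
\E F(S_N/\sqrt N)\le C\,\E F(S_n/\sqrt n)\qquad\text{for }m\le n\le N.
\]
\end{Lemma}

\begin{proof}
Put $a_j=\E F(S_j/\sqrt n)$. By Jensen's inequality, $(a_j)$ is nondecreasing and $a_{jn}\le j^pa_n$. For an independent Poisson variable $P$ with mean $n$ we get
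\[
\IP(P\ge n)\,a_n\le\E a_P\le\E[(1+P/n)^p]\,a_n,
\]
so $a_n\asymp\E a_P$. Here $S_P=\sum_kP_ke_k$ with independent Poisson variables $P_k$ of mean $u=n/m\ge1$. A centred vector $Y$ and an independent copy $Y'$ satisfy $\E F(Y)\le\E F(Y-Y')\le2^p\,\E F(Y)$. Hence
\begin{equation}\label{poiss}
\E F(S_n/\sqrt n)\asymp\E F\Bigl(m^{-1/2}\sum_{k=1}^mY_k^{(u)}e_k\Bigr),\qquad Y^{(u)}_k=\frac{P_k-P_k'}{\sqrt u}.
\end{equation}
The same holds with $N$ and $u'=N/m$ in place of $n$ and $u$.

Let $\Psi_u(x)=x\sqrt u\,\log(1+x/\sqrt u)$. Uniformly in $u\ge1$ and $x\ge0$,
\[
c\,e^{-C\Psi_u(x)}\le\IP(|Y_1^{(u)}|\ge x)\le4\,e^{-\Psi_u(x)/8}.
\]
The upper bound follows from Bennett's inequality. For the lower bound, Stirling's formula gives $\IP(P_1=j)\ge cj^{-1/2}e^{-\Psi_u(z)}$ for integers $j=u+z\sqrt u\ge u$. Sum over the at least $\sqrt u$ integers with $z\in[x,x+2]$, and use $\IP(P_1'\le u)\ge c$ and $\Psi_u(x+2)+\log(3+x)\le C(1+\Psi_u(x))$.

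Now $\Psi_u$ is nondecreasing in $u$, and $\Psi_u(x/A)\le\Psi_u(x)/A$ for $A\ge1$. So there is an absolute constant $A\ge1$ with
\[
\IP(|Y_1^{(u')}|\ge x)\le A\,\IP(A|Y_1^{(u)}|\ge x)\qquad\text{for all }x\ge0.
\]
With independent Bernoulli variables $\delta_k$ of mean $1/A$, we can therefore couple so that $\delta_k|Y_k^{(u')}|\le A|Y_k^{(u)}|$. Write $\tilde e_k=m^{-1/2}e_k$. Jensen's inequality and the contraction principle for random signs give
\[
\E F\Bigl(\sum_kY_k^{(u')}\tilde e_k\Bigr)\le\E F\Bigl(A\sum_k\delta_kY_k^{(u')}\tilde e_k\Bigr)\le A^{2p}\,\E F\Bigl(\sum_kY_k^{(u)}\tilde e_k\Bigr).
\]
Together with \eqref{poiss}, this proves the lemma.
\end{proof}

\section{A dual estimate for the Wasserstein metric}\label{sec_dual}

If $\mu$ has a density bounded from below, then $\rho_p(\mu,\nu)$ is bounded by a negative Sobolev norm of $\nu-\mu$, see \cite{Pey18,GT21}. We need a substitute for arbitrary $\mu$.

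\begin{Definition}
A pair $(v,\sigma)$ is \emph{admissible} if $\sigma:\R^d\to(0,\infty)$ is $1$-Lipschitz for $|\cdot|$, and $v:\R^d\to\R$ is locally Lipschitz with $|\nabla v|\le\sigma^{p-1}$ almost everywhere. For a finite measure $\mu$ and a signed measure $\Delta$ of total mass zero, both with finite $p$th moment, we set
\[
\cE(\Delta)=\cE_\mu(\Delta)=\sup\{\Delta(v)-\mu(\sigma^p):(v,\sigma)\text{ admissible}\}.
\]
\end{Definition}

The functional $\cE$ is nonnegative, even and convex, and $\cE(0)=0$. For $t\ge1$, the pair $(t^{1-p}v,\sigma/t)$ is admissible along with $(v,\sigma)$, so $\cE(t\Delta)\le t^p\cE(\Delta)$. Every admissible pair satisfies
\begin{equation}\label{jump}
|v(x)-v(y)|\le|x-y|\,(\sigma(x)+|x-y|)^{p-1}\le\tfrac12\sigma(x)^p+C\|x-y\|^p.
\end{equation}

\begin{Lemma}\label{dual}
If $\mu$ and $\nu$ have equal mass and finite $p$th moments, then $\rho_p^p(\mu,\nu)\asymp\cE_\mu(\nu-\mu)$.
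\end{Lemma}

\begin{proof}
Integrating \eqref{jump} against an optimal transport gives $\cE(\nu-\mu)\le C\rho_p^p(\mu,\nu)$. For the converse we may take the norm to be Euclidean. Let $M>0$ be a constant to be chosen. As in \cite[Section 3]{GT21},
\[
\rho_p(\mu,\nu)\le\rho_p\Bigl(\mu,\frac{M\mu+\nu}{M+1}\Bigr)+\Bigl(\frac M{M+1}\Bigr)^{1/p}\rho_p(\mu,\nu),
\]
so it suffices to bound $\rho_p^p((M+1)\mu,M\mu+\nu)$. By Kantorovich duality, this is the supremum of
\begin{equation}\label{kant}
\nu(\psi)-\mu(\phi)-M\mu(h),\qquad h=\phi-\psi,
\end{equation}
over bounded continuous functions with $\psi(y)-\phi(x)\le|x-y|^p$. Adding a small constant to $\phi$, we may assume $\inf h>0$. The function
\[
\sigma(x)=\inf_z\bigl(h(z)^{1/p}+|x-z|\bigr)
\]
is $1$-Lipschitz and bounded away from zero, and $\sigma^p\le h$. Let $\mathsf d(x,y)$ be the infimum of the line integral of $\sigma^{p-1}$ over rectifiable curves from $x$ to $y$. We claim that
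\begin{equation}\label{chain}
\psi(y)-\phi(x)\le C_0\bigl(\mathsf d(x,y)+\sigma(y)^p\bigr),
\end{equation}
where $C_0$ depends only on $p$.

Fix such a curve. Put $x_0=x$, and let $x_{i+1}$ be the first point after $x_i$ at distance $\sigma(x_i)/2$ from $x_i$. The procedure ends at a point $x_k$ with $|y-x_k|<\sigma(x_k)/2$. Choose $z_i$ with $h(z_i)^{1/p}+|x_i-z_i|\le2\sigma(x_i)$. Applying the constraint along $x,z_0,\dots,z_k,y$ gives
\[
\psi(y)-\phi(x)\le|x-z_0|^p+\sum_{i<k}|z_i-z_{i+1}|^p+|z_k-y|^p+\sum_{i\le k}h(z_i)\le C\sum_{i\le k}\sigma(x_i)^p.
\]
For $i<k$, the integral of $\sigma^{p-1}$ over the arc from $x_i$ to $x_{i+1}$ is at least $2^{-p}\sigma(x_i)^p$. Moreover $\sigma(x_k)\le2\sigma(y)$. This proves \eqref{chain}.

Now let $w(y)=\inf_x(\phi(x)+C_0\mathsf d(x,y))+C_0\sigma(y)^p$. Then $\psi\le w\le\phi+C_0\sigma^p$, and $(w/C_1,\sigma)$ is admissible for $C_1=(1+p)C_0$. With $M=C_0+C_1$, the expression \eqref{kant} is at most
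\[
(\nu-\mu)(w)-C_1\mu(\sigma^p)\le C_1\,\cE(\nu-\mu).\qedhere
\]
\end{proof}

On the cube $B$ we combine this lemma with a dyadic expansion. Let $\cP_l$ be the partition of $B$ into dyadic cubes of side $r_l=2^{-l}$. For a signed measure $\Delta$ on $B$, let $\Delta_l$ be the function equal to $\Delta(Q)/\lambda(Q)$ on $Q\in\cP_l$. For a function $g$ we write $g_l=(g\lambda)_l$. Put $D_l=(|\Delta_{l+1}|)_l$. If $\Delta(B)=0$ and $v$ is Lipschitz, then
\begin{equation}\label{dyadic}
\Delta(v)=\sum_{l\ge0}\Delta(v_{l+1}-v_l)\le C\sum_{l\ge0}r_l\int_BD_l\,|\nabla v|\,\dd x,
\end{equation}
because $|v_{l+1}-v_l|\le Cr_l\,(|\nabla v|)_l$ by the Poincar\'e inequality.

In particular, let $g\ge0$ be a function on $B$ with integral $\bar g\ge\frac12$, and let $z\in\R$. For $\Delta=(g-\bar g)\,\cU$ one has $\|D_l\|_{L^p}\le2\|(g-z)_{l+1}\|_{L^p}$. Lemma~\ref{dual}, \eqref{dyadic} and the inequalities of H\"older and Young give
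\begin{equation}\label{sobolev}
\rho_p(\bar g\,\cU,g\,\cU)\le C\sum_{l\ge0}r_l\,\|(g-z)_l\|_{L^p(B)}.
\end{equation}

\section{Analysis of the uniform measure}\label{sec_uni}

As in \cite{DSS13,BB13}, lower bounds come from a problem in which mass may leave through the boundary. For a cube $Q$ we set
\[
R_Q(\mu,\nu)=\inf_\pi\Bigl\{\int\|x-y\|^p\,\dd\pi+\int_Q\operatorname{dist}(x,Q^c)^p\,(\mu-\pi_1)(\dd x)\Bigr\}.
\]
The infimum is over measures $\pi$ whose marginals satisfy $\pi_1\le\mu|_Q$ and $\pi_2\le\nu|_Q$, and the distance refers to $\|\cdot\|$. Multiplying $\pi$ by the density of $\mu\wedge\mu'$ with respect to $\mu$ shows that
\[
|R_Q(\mu,\nu)-R_Q(\mu',\nu)|\le(\operatorname{diam}Q)^p\,\|\mu-\mu'\|_\TV.
\]
Let $\eta$ be a Poisson process on $\R^d$ of intensity one, let $B_L=[0,L]^d$, and put
\[
\overline b(L)=L^{-d}\,\E\rho_p^p\bigl(\eta(B_L)\,\cU(B_L),\eta|_{B_L}\bigr),\qquad \underline b(L)=L^{-d}\,\E R_{B_L}(\lambda,\eta).
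\]

\begin{Proposition}\label{constants}
Let $b=\liminf_{L\to\infty}\underline b(L)$. Then $\limsup_{L\to\infty}\overline b(L)\le b$.
\end{Proposition}

The first step of the proof is a version of the stationarisation argument of \cite{HS13,HW26}. The second fits the resulting transport into a cube.

\begin{proof}
We may assume $b<\infty$.

\emph{Step 1: a stationary transport without drift.} Let $\sC=\IP(\dd\eta)\,\eta(\dd y)$ be the Campbell measure. Let $\cK$ be the set of nonnegative $w\in L^2(\sC)$ such that, almost surely,
\begin{equation}\label{alloc}
\sum_{y\in\eta}w(\eta,y)\le1\qquad\text{and}\qquad\int w(\eta-x,y-x)\,\dd x\le1\ \text{ for all }y\in\eta.
\end{equation}
This set is convex and bounded. By stationarity and Fatou's lemma it is closed, hence weakly compact.

Write a transport that is optimal for $R_{B_L}(\lambda,\eta)$ up to an error $1$ as $u(\eta,x,y)\,\dd x\,\eta(\dd y)$, with $u$ measurable and zero unless $x,y\in B_L$. Then
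\[
w_L(\eta,y)=L^{-d}\int u(\eta+x,x,y+x)\,\dd x
\]
belongs to $\cK$, and $\int\|y\|^pw_L\,\dd\sC\le\underline b(L)+L^{-d}$. The quantity $1-\int w_L\,\dd\sC$ is the expected fraction of $B_L$ that is not transported. Distinguishing whether the distance to $B_L^c$ exceeds $\sqrt L$, we bound it by $CL^{-1/2}+(\underline b(L)+L^{-d})L^{-p/2}$.

Take a weak limit $w\in\cK$ along a sequence with $\underline b(L)\to b$. Testing with $\ind_{\{\|y\|\le r\}}$ and $\|y\|^p\ind_{\{\|y\|\le r\}}$ and letting $r\to\infty$, we obtain
\[
\int w\,\dd\sC=1,\qquad\int\|y\|^pw\,\dd\sC\le b.
\]
By stationarity, also $\E\sum_{y\in\eta\cap B}\int w(\eta-x,y-x)\,\dd x=1$. So both inequalities in \eqref{alloc} are almost surely equalities. Finally, we replace $w$ by $\frac12(w(\eta,y)+w(-\eta,-y))$. This preserves all these properties, and
\[
T(\eta)=\sum_{y\in\eta}y\,w(\eta,y)\qquad\text{satisfies}\qquad\E|T|^p<\infty,\quad\E T=0.
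\]

\emph{Step 2: localisation.} Fix $\ell\ge1$ and a smooth $\chi:\R^d\to[0,1]$ with compact support in $(0,1)^d$. Put $\chi_L=\chi(\cdot/L)$. Dyadic averages now refer to the cube $B_L$. For large $L$, choose $m$ with $Lr_m\in[\ell,2\ell)$, and define
\[
g^{(1)}(x)=\sum_{y\in\eta}\chi_L(y)\,w(\eta-x,y-x),\qquad g^{(2)}=\bigl((1-\chi_L)\,\eta|_{B_L}\bigr)_m.
\]
The function $w$ transports $\chi_L\eta$ to $g^{(1)}\lambda$ at an expected cost of at most $bL^d$. Mass that ends outside $B_L$ travels a distance of at least $c_\chi L$. We spread this mass uniformly over $B_L$ instead, at an expected cost of at most
\[
C_\chi L^d\int_{\{\|y\|\ge c_\chi L\}}\|y\|^pw\,\dd\sC=o(L^d).
\]
Transporting $(1-\chi_L)\eta|_{B_L}$ to $g^{(2)}\lambda$ costs at most $C\ell^pL^d\int_B(1-\chi)\,\dd x$ in expectation. So $\eta|_{B_L}$ has been moved to a density on $B_L$ of the form $g^{(1)}+g^{(2)}+\mathrm{const}$.

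On the event $\{\eta(B_L)\ge L^d/2\}$ we apply the rescaled form of \eqref{sobolev} to this density. The complementary event contributes at most $CL^pe^{-cL^d}$ to $\overline b(L)$. With the seminorm
\[
[g]=L\sum_{l\ge0}r_l\,\sup_{x\in B_L}\E[|g_l(x)|^p]^{1/p},
\]
we obtain
\begin{equation}\label{loc}
\overline b(L)^{1/p}\le\Bigl(b+C\ell^p\int_B(1-\chi)\,\dd x\Bigr)^{1/p}+C\,[g^{(1)}-\chi_L]+C\,[g^{(2)}-1+\chi_L]+o(1).
\end{equation}

Since $\sum_yw(\eta,y)=1$, Taylor's formula gives
\[
\bigl|L\,(g^{(1)}-\chi_L)(x)-\nabla\chi(x/L)\cdot T(\eta-x)\bigr|\le C_\chi\sum_{y\in\eta-x}\min(|y|,|y|^2/L)\,w(\eta-x,y).
\]
By Jensen's inequality and dominated convergence, the right hand side tends to zero in $L^p(\IP)$, uniformly in $x$. The averages of $\nabla\chi(x/L)\cdot T(\eta-x)$ at level $l$ are bounded in $L^p(\IP)$, uniformly in $l$ and $L$. For fixed $l$ they tend to zero in $L^p(\IP)$: approximate $\nabla\chi$ uniformly by step functions, and apply the mean ergodic theorem with $\E T=0$. Hence $[g^{(1)}-\chi_L]\to0$.

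Rosenthal's inequality for Poisson integrals gives
\[
[g^{(2)}-\E g^{(2)}]\le C\sum_{l\ge0}Lr_l\,\max(Lr_l,\ell)^{-d/2}\le C\ell^{1-d/2}.
\]
The function $\E g^{(2)}-1+\chi_L=\chi_L-(\chi_L)_m$ is bounded by $C_\chi\ell/L$, and its averages at levels $l\le m$ vanish. So its seminorm is at most $C_\chi\ell^2/L$. In \eqref{loc} we now let $L\to\infty$, then $\int\chi\,\dd x\to1$, and finally $\ell\to\infty$.
\end{proof}

\section{Proof of the high resolution formula}\label{sec_hrf}

\subsection{The cost within small cubes}

For $L\ge1$, partition $\R^d$ into a grid of half-open cubes of side $LN^{-1/d}$, and let $Q(x)$ be the cube containing $x$. Following \cite{DSS13}, we use the intermediate measure
\[
\nu_{N,L}=\sum_Q\hat\mu_N(Q)\,\mu(\,\cdot\,|Q),
\]
where the sum is over cubes with $\mu(Q)>0$. It is the conditional expectation of $\hat\mu_N$ given the masses $(\hat\mu_N(Q))_Q$. As $N\to\infty$,
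\begin{equation}\label{masses}
N\mu(Q(x))\to L^df(x)\ \text{ for $\mu_a$-a.e.\ }x,\qquad N\mu(Q(x))\to\infty\ \text{ in $\mu_s$-measure}.
\end{equation}
The first statement is Lebesgue's differentiation theorem. For the second, let $F\subset Z$ be compact. Only $o(N)$ cubes meet $F$, so those among them with $N\mu(Q)\le M$ have total mass $o(1)$, for any fixed $M$. Inner regularity of $\mu_s$ gives the claim.

\begin{Proposition}\label{small}
The constant $b$ is finite, and the following holds for every probability measure $\mu$.
\begin{itemize}
\item[(i)] Every transport sequence satisfies
\[
\lim_{K\to\infty}\liminf_{N\to\infty}N^{p/d}\,\E\int_{\{x\notin Z\}}\min(\|x-y\|,KN^{-1/d})^p\,\dd\xi_N\ge b\,I_p(\mu).
\]
\item[(ii)] If $I_p(\mu)<\infty$ and
\begin{equation}\label{balance}
\lim_{L\to\infty}\limsup_{N\to\infty}N^{p/d}\,\E\rho_p^p(\mu,\nu_{N,L})=0,
\end{equation}
then $N^{p/d}\,V_{N,p}(\mu)^p\to b\,I_p(\mu)$.
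\end{itemize}
\end{Proposition}

\begin{proof}
Fix $L$. With $Q=Q(x)$, put
\[
\overline u_N(x)=\frac{N^{p/d}}{\mu(Q)}\,\E\rho_p^p(\nu_{N,L}|_Q,\hat\mu_N|_Q),\qquad\underline u_N(x)=\frac{N^{p/d}}{\mu(Q)}\,\E R_Q(\mu_a,\hat\mu_N).
\]
Both functions are bounded by $CL^p$. We claim that, $\mu_a$-almost everywhere,
\begin{equation}\label{blowup}
\overline u_N\to f^{-p/d}\,\overline b(Lf^{1/d}),\qquad\underline u_N\to f^{-p/d}\,\underline b(Lf^{1/d}).
\end{equation}
Multiply lengths by $(Nf(x))^{1/d}$ and masses by $N$, so that $Q(x)$ becomes a translate of $B_{Lf(x)^{1/d}}$. For $\mu_a$-almost every $x$, the rescaled restrictions of $\mu$ and $\mu_a$ converge to Lebesgue measure in total variation, by the differentiation theorem. So the law of the rescaled sample in $Q(x)$ converges to that of the Poisson process in total variation. For a bounded number of points, both costs are uniformly continuous in their first argument with respect to total variation. They grow at most linearly in the number of points, whose second moment stays bounded. This proves \eqref{blowup}.

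(i) Use the restriction of $\xi_N$ to $(Q\setminus Z)\times Q$ in the definition of $R_Q$. This gives
\[
\sum_QR_Q(\mu_a,\hat\mu_N)\le\int_{\{x\notin Z\}}\min(\|x-y\|,KN^{-1/d})^p\,\dd\xi_N\qquad\text{for }K\ge L\operatorname{diam}B.
\]
The expectation of the left hand side is $N^{-p/d}\mu(\underline u_N)$. By \eqref{blowup}, the limit in (i) is therefore at least $\int_{\{f>0\}}f^{1-p/d}\,\underline b(Lf^{1/d})\,\dd x$. Let $L\to\infty$ and apply Fatou's lemma. For $\mu=\cU$, this bound and \eqref{order} show that $b<\infty$.

(ii) By \eqref{crude} and Jensen's inequality, $\overline u_N(x)\le CL^p(N\mu(Q(x)))^{-1/d}$. So $\mu_s(\overline u_N)\to0$ by \eqref{masses}. Subadditivity and \eqref{blowup} yield
\[
\limsup_{N\to\infty}N^{p/d}\,\E\rho_p^p(\nu_{N,L},\hat\mu_N)\le\lim_{N\to\infty}\mu(\overline u_N)=\int_{\{f>0\}}f^{1-p/d}\,\overline b(Lf^{1/d})\,\dd x.
\]
The function $\overline b$ is bounded, by $\overline b(L)\le CL^p$ and Proposition~\ref{constants}. So the upper limit of the last integral as $L\to\infty$ is at most $b\,I_p(\mu)$. The triangle inequality and \eqref{balance} give the upper bound for $V_{N,p}(\mu)$, and (i) gives the lower bound.
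\end{proof}

\subsection{The cost of balancing the cubes}

In this subsection $(\xi_n)$ is a $p$-local transport sequence for $\mu$. Then
\[
\mathfrak c:=\limsup_{n\to\infty}n^{p/d}\,\E\int\|x-y\|^p\,\dd\xi_n<\infty,
\]
and in particular $\mu$ has a finite $p$th moment. Our aim is to prove \eqref{balance}.

Consider a decomposition $\mu=\frac1m\sum_{k=1}^m\mu_k$ into probability measures, and write $\mu_k=m\chi_k\,\mu$ with $\chi_k\ge0$ and $\sum_k\chi_k=1$. Give each $X_i$ independently a label $J_i$, equal to $k$ with probability $\chi_k(X_i)$. The labels are independent and uniform, and $X_i$ has law $\mu_{J_i}$ given $J_i$. Set
\[
W_n=\frac1n\sum_{i=1}^n\mu_{J_i}=\E[\hat\mu_n\,|\,J_1,\dots,J_n].
\]
Convexity alone bounds $\cE(t(W_n-\mu))$ linearly in $t$. The next lemma improves the factor $t$ to $t^p$, up to small errors.

\begin{Lemma}\label{linear}
For every $K\ge1$ there is a sequence $\eps_n\to0$ such that
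\[
n^{p/d}\,\E\,\cE\bigl(t(W_n-\mu)\bigr)\le C\Bigl(t^p\,\mathfrak c+\omega(K)+K^p\,\frac mn\Bigr)+\eps_n
\]
for all $t\in(0,1]$, all $m\le n$ and all decompositions of $\mu$ into $m$ parts.
\end{Lemma}

\begin{proof}
Let $\pi=\E[\xi_n\,|\,J_1,\dots,J_n]$. Then $\pi\in\cM(\mu,W_n)$ and $\E\pi=\E\xi_n$. For $p=1$ the claim follows from convexity and Lemma~\ref{dual}. So let $p>1$ and $p'=p/(p-1)$.

Write $W_n=(1+\zeta)\mu$. The variable $1+\zeta(y)$ is the average of $n$ independent variables $m\chi_{J_i}(y)\in[0,m]$ of mean one. Thus $\E\zeta(y)^2\le m/n$, and
\begin{equation}\label{dens}
\E\,W_n(\zeta>1)\le2\int\E\zeta^2\,\dd\mu\le2m/n.
\end{equation}

Let $r=CKn^{-1/d}$ be such that $\|z\|\le Kn^{-1/d}$ implies $|z|\le r$. Consider a grid of side $r$, and let $jQ$ be the cube concentric with $Q$ of side $jr$. Call $Q$ \emph{good} if $\mu(7Q)>0$ and $\|\mu(\,\cdot\,|7Q)-\cU(7Q)\|_\TV\le\theta$. Let $G$ be the union of the good cubes. For each fixed $\theta>0$, the differentiation theorem gives $\mu_a(G^c)\to0$ as $n\to\infty$. We let $\theta=\theta_n\le1$ tend to zero so slowly that this remains true.

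Let $(v,\sigma)$ be admissible, and let $H(x)$ be the supremum of the Lebesgue averages of $\sigma^{p-1}$ over Euclidean balls with centre $x$ and radius at most $2r$. The pointwise Sobolev inequality (see \cite{Haj96}) gives
\begin{equation}\label{haj}
|v(x)-v(y)|\le C|x-y|\,(H(x)+H(y))\qquad\text{for }|x-y|\le r.
\end{equation}
It holds at all points because $v$ is continuous. For a good cube $Q$, put $\bar\mu=\mu(7Q)\,\cU(7Q)$ and $S=\sup_{7Q}\sigma^p$. On $3Q$, the function $H$ depends only on $\sigma|_{7Q}$ and satisfies $H^{p'}\le S$. We replace $\mu$ by $\bar\mu$, apply the Hardy--Littlewood inequality in $L^{p'}$, and replace $\bar\mu$ by $\mu$ again. This gives
\begin{equation}\label{maximal}
\int_{3Q}H^{p'}\,\dd\mu\le C\int_{7Q}\sigma^p\,\dd\mu+C\theta S\,\mu(7Q)\le C\int_{7Q}(\sigma^p+\theta r^p)\,\dd\mu,
\end{equation}
where the last step uses $S\le C(\inf_{7Q}\sigma^p+r^p)$.

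Let $A$ be the set of pairs $(x,y)$ with $x\in G$, $\|x-y\|\le Kn^{-1/d}$ and $\zeta(y)\le1$. Both marginals of $\pi|_A$ are at most $2\mu$ and are carried by the cubes $3Q$ with $Q$ good. The cubes $7Q$ have bounded overlap. So \eqref{haj}, \eqref{maximal} and Young's inequality yield
\[
t\int_A|v(x)-v(y)|\,\dd\pi\le\tfrac12\bigl(\mu(\sigma^p)+\theta r^p\bigr)+Ct^p\int\|x-y\|^p\,\dd\pi.
\]
On $A^c$ we use \eqref{jump}. Taking the supremum over $(v,\sigma)$, we get
\[
\cE\bigl(t(W_n-\mu)\bigr)\le\theta r^p+Ct^p\int\|x-y\|^p\,\dd\pi+C\int_{A^c}\|x-y\|^p\,\dd\pi.
\]
By the definition of $\omega$ and by \eqref{dens},
\[
n^{p/d}\,\E\int_{A^c}\|x-y\|^p\,\dd\pi\le\omega(K)+o(1)+K^p\bigl(\mu_a(G^c)+2m/n\bigr).
\]
The terms that tend to zero do not depend on the decomposition, and the lemma follows.
\end{proof}

\begin{Proposition}\label{bootstrap}
If $\mu$ has a $p$-local transport sequence, then \eqref{balance} holds.
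\end{Proposition}

\begin{proof}
Fix $0<\beta<\alpha<1$, and put $m=\lceil\beta N\rceil$ and $n=\lceil\alpha N\rceil$. Take a copy $\xi_m'$ of $\xi_m$, built from points $X_1',\dots,X_m'$ that are independent of $(X_i)$. Disintegrating it as
\[
\xi_m'=\frac1m\sum_{k=1}^m\mu_k\otimes\delta_{X_k'}
\]
gives a random decomposition of $\mu$ into $m$ parts. Write $\nu=\nu_{N,L}=(1+z)\mu$, and put $\tilde\nu=\sum_k\nu(\chi_k)\,\mu_k$.

\emph{Step 1: from $\mu$ to $\tilde\nu$.} We condition on the decomposition. The conditional expectation of $W_N$ given the sample is $\sum_k\hat\mu_N(\chi_k)\mu_k$. Hence its conditional expectation given $(\hat\mu_N(Q))_Q$ is $\tilde\nu$. We apply Lemma~\ref{dual}, Jensen's inequality, and Lemma~\ref{compare} with $e_k=\mu_k-\mu$ and $F=\cE(\,\cdot\,/\sqrt N)$. This gives
\[
\E\rho_p^p(\mu,\tilde\nu)\le C\,\E\,\cE(W_N-\mu)\le C\,\E\,\cE\bigl(\sqrt{n/N}\,(W_n-\mu)\bigr).
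\]
Lemma~\ref{linear} is uniform in the decomposition. So, for all $L$ and $K$,
\begin{equation}\label{step1}
\limsup_{N\to\infty}N^{p/d}\,\E\rho_p^p(\mu,\tilde\nu)\le C\alpha^{-p/d}\bigl(\alpha^{p/2}\,\mathfrak c+\omega(K)+K^p\beta/\alpha\bigr).
\end{equation}

\emph{Step 2: from $\tilde\nu$ to $\nu$.} The measure $\Gamma=\frac1m\sum_k\mu_k\otimes\mu_k$ is symmetric with marginals $\mu$, and $(1+z(x))\,\Gamma\in\cM(\nu,\tilde\nu)$. The part $(1+\min(z(x),z(y)))\,\Gamma$ of this transport has equal marginals, so the corresponding mass need not be moved. Therefore
\[
\rho_p^p(\nu,\tilde\nu)\le\int(z(x)-z(y))_+\,\|x-y\|^p\,\dd\Gamma\le\int|z(x)|\,\|x-y\|^p\,\dd\Gamma.
\]
The function $z$ is independent of $\Gamma$, and
\[
e(x):=\E|z(x)|\le\min\bigl(2,(N\mu(Q(x)))^{-1/2}\bigr).
\]
In the $k$th summand of $\Gamma$ we use $\|x-y\|\le\|x-X_k'\|+\|y-X_k'\|$, and we split each of these two distances at $K'm^{-1/d}$. With \eqref{masses} we obtain
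\[
\limsup_{N\to\infty}N^{p/d}\,\E\rho_p^p(\nu,\tilde\nu)\le C\beta^{-p/d}\Bigl((K')^p\int\min\bigl(2,(L^df)^{-1/2}\bigr)\,\dd\mu_a+\omega(K')\Bigr).
\]
This tends to zero if we let $L\to\infty$ and then $K'\to\infty$.

Consequently, $\limsup_L\limsup_NN^{p/d}\,\E\rho_p^p(\mu,\nu_{N,L})$ is at most a constant times the right hand side of \eqref{step1}. Let $\beta\to0$, then $K\to\infty$, and finally $\alpha\to0$. The bound tends to zero because $p/2>p/d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
We first prove the three statements with $b^{1/p}$ in place of $\kappa_p$. Part (i) follows from Proposition~\ref{small}(i).

If $\mu$ has a $p$-local transport sequence, then $I_p(\mu)<\infty$ by (i), and Propositions~\ref{bootstrap} and~\ref{small}(ii) give \eqref{HR}. Conversely, assume \eqref{HR} and let $\xi_N$ be optimal transports. The function
\[
\|x-y\|^p-\ind_{\{x\notin Z\}}\min(\|x-y\|,KN^{-1/d})^p
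\]
is nonnegative. It is at least $\frac12\|x-y\|^p$ if $x\in Z$ or $\|x-y\|>2KN^{-1/d}$. Subtracting Proposition~\ref{small}(i) from the $p$th power of \eqref{HR} therefore shows that $\omega(2K)\to0$. This proves (ii).

For (iii), the transports that are optimal at the exponent $q$ satisfy
\[
\omega(K)\le K^{p-q}\,\limsup_{N\to\infty}N^{q/d}\,V_{N,q}(\mu)^q,
\]
so they are $p$-local.

Finally, (iii) applies to $\cU$ by \eqref{order}. Hence the limit $\kappa_p$ exists and equals $b^{1/p}$.
\end{proof}

\section{The high resolution formula on a bounded domain}\label{sec_dom}

\subsection{An estimate on the cube}

In this section, constants may also depend on $\mu$, $\Omega$ and the constants in the hypotheses. They do not depend on $N$, $L$ or the cut-off parameters $K$ and $M$.

\begin{Proposition}\label{cube}
Let $p>d/2$, and let $\mu$ be a finite measure on $B$ that satisfies the assumptions of Theorem~\ref{thm2}(i), apart from normalisation. For $N\ge L^d$, let $\Delta$ be a random signed measure on $B$, depending on $N$ and $L$, with $\Delta(B)=0$. Assume that, for all Borel sets $A$ and all $q\ge1$,
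\begin{equation}\label{moments}
\begin{gathered}
\E|\Delta(A)|\le C\sqrt{\mu(A)/N},\qquad\E\|\Delta\|_\TV\le CL^{-d/2},\\
\E[|\Delta(A)|^q]^{1/q}\le C_q\bigl(\sqrt{\mu(A)/N}+1/N\bigr).
\end{gathered}
\end{equation}
For fixed $\Lambda\ge1$, let $Y$ be the supremum of
\[
\Delta(v)-\frac1\Lambda\int\sigma^p\,\dd(\mu+|\Delta|)
\]
over all $\Lambda$-Lipschitz $\sigma:B\to(0,\infty)$ and all Lipschitz $v$ with $|\nabla v|\le\Lambda\sigma^{p-1}$. Then
\[
\lim_{L\to\infty}\limsup_{N\to\infty}N^{p/d}\,\E Y=0.
\]
\end{Proposition}

\begin{proof}
Put $\gamma=2p/d-1$. Since $d\ge3$, we have $0<\gamma<p-1$. Fix $\alpha\in(\gamma,p-1)$ and let $\delta=KN^{-1/d}$.

\emph{Step 1: a deterministic bound.} We show that
\begin{equation}\label{determ}
Y\le C\delta^{p-1}\sum_lr_l\int_BD_l\,\dd x+C\sum_{l:\,r_l>\delta}r_l^p\int_BD_l\,\min(1,D_l/f)^\alpha\,\dd x.
\end{equation}
By \eqref{dyadic}, $\Delta(v)\le C\sum_lr_l\int D_l\,\sigma^{p-1}\,\dd x$. Let $\eps\le1/(2\Lambda\sqrt d)$. We split the pairs $(l,x)$ into three groups.

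If $r_l\le\eps\sigma(x)$, then $\sigma(x)\le2\sigma$ on the cube $Q\in\cP_l$ containing $x$. As $\int_QD_l\,\dd x\le|\Delta|(Q)$, these pairs contribute at most
\[
C\sum_lr_l\int\ind_{\{r_l\le2\eps\sigma\}}\,\sigma^{p-1}\,\dd|\Delta|\le C\eps\int\sigma^p\,\dd|\Delta|.
\]
We fix $\eps$ so small that this is at most $\Lambda^{-1}\int\sigma^p\,\dd|\Delta|$.

The pairs with $\eps\sigma(x)\le\delta$ are covered by the first sum in \eqref{determ}.

For the remaining pairs, $r_l>\delta$ and $u_l:=\eps\sigma(x)/r_l<1$. Let $\theta=(p-1)/\alpha-1>0$. At each $x$, the sum of $u_l^\theta$ over these $l$ is bounded. Hence $\Lambda^{-1}\sigma^pf\ge c\sum_lr_l^p\,u_l^{p+\theta}f$, where the sum runs over the same $l$. Finally,
\[
CD_l\,u_l^{p-1}-cf\,u_l^{p+\theta}\le C'D_l\,\min(1,D_l/f)^\alpha,
\]
because the left hand side is positive only if $u_l^{1+\theta}\le CD_l/(cf)$. This proves \eqref{determ}.

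\emph{Step 2: expectations.} Let $t_l=(Nr_l^d)^{-1/2}$. Let $m_l$ be the function equal to $\mu(Q)/\lambda(Q)$ on $Q\in\cP_l$, and put $m^*=\sup_lm_l$. By \eqref{moments} and the Cauchy--Schwarz inequality,
\[
\sum_lr_l\,\E\int_BD_l\,\dd x\le C\sum_lr_l\min(t_l,L^{-d/2})\le CN^{-1/d}L^{1-d/2}.
\]
With $j_l=t_l\sqrt{m_l}$, we claim that every $Q\in\cP_l$ satisfies
\[
\E\int_QD_l\min(1,D_l/f)^\alpha\,\dd x\le C\int_Qj_l\min(1,j_l/f)^\alpha\,\dd x.
\]
One always has $\E D_l\le Cj_l$. If $N\mu(Q)\ge1$, then also $\E D_l^{1+\alpha}\le Cj_l^{1+\alpha}$ on $Q$, which gives the claim. If $N\mu(Q)<1$, then $m_l\le j_l$ on $Q$. So $f\le2j_l$ on at least half of $Q$, and the claim follows again. Since $N^{p/d}r_l^p\,t_l=t_l^{-\gamma}$, we arrive at
\[
N^{p/d}\,\E Y\le CK^{p-1}L^{1-d/2}+C\,S,
\]
where, with $\tau=K^{-d/2}$,
\[
S=\sum_{l:\,t_l<\tau}\int_Bt_l^{-\gamma}\sqrt{m_l}\,\min\bigl(1,t_l\sqrt{m_l}/f\bigr)^\alpha\,\dd x.
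\]
It remains to show that $S\to0$ as $\tau\to0$, uniformly in $N$.

\emph{Step 3: the case $a>1$.} Let $g>0$ be a function with $\int_Bg^{p/d}f^{-\gamma}\,\dd x<\infty$. The sequence $z_l=t_l\sqrt g/f$ is geometric, and $0<\gamma<\alpha$. So the pairs $(l,x)$ with $m_l(x)\le g(x)$ contribute to $S$ at most
\begin{equation}\label{domin}
\int_B\frac{g^{p/d}}{f^{\gamma}}\sum_{l:\,t_l<\tau}z_l^{-\gamma}\min(1,z_l)^\alpha\,\dd x\le C\int_B\frac{g^{p/d}}{f^{\gamma}}\,\min\bigl(1,\tau\sqrt g/f\bigr)^{\alpha-\gamma}\,\dd x.
\end{equation}
This bound does not depend on $N$, and it tends to zero with $\tau$ by dominated convergence. If $a>1$, we take $g=m^*$, which covers all pairs. Indeed, $m^*\in L^a$ by Doob's inequality. Condition \eqref{range} reads $\frac p{da}+\frac\gamma s\le1$, so $g^{p/d}f^{-\gamma}$ is integrable by H\"older's inequality.

\emph{Step 4: the case $a=1$.} Here a stopping argument replaces Doob's inequality. If $w_l=w_0\,2^{-ld\gamma/2}$ with $w_0>0$, and $M_0\ge0$, then
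\begin{equation}\label{stop}
\sum_l\int_{\{m_l>M_0\}}w_l\sqrt{m_l}\,\min\bigl(1,\sqrt{m_l}/w_l\bigr)^{\alpha/\gamma}\,\dd x\le C\,\mu(m^*>M_0),
\end{equation}
with $C$ independent of $w_0$ and $M_0$. To see this, fix an integer $i\ge0$. Among all dyadic cubes $Q\in\cP_k$, $k\ge0$, on which $m_k>\max(M_0,4^{-i}w_k^2)$, consider the maximal ones. They are disjoint subsets of $\{m^*>M_0\}$. For each of them, Jensen's inequality gives
\[
\sum_{l\ge k}w_l\int_Q\sqrt{m_l}\,\dd x\le Cw_k\int_Q\sqrt{m_k}\,\dd x\le C\,2^i\mu(Q).
\]
Now \eqref{stop} follows from $\min(1,z)^{\alpha/\gamma}\le C\sum_{i\ge0}2^{-i\alpha/\gamma}\ind_{\{z>2^{-i}\}}$ and $\alpha>\gamma$.

For $a=1$, condition \eqref{range} forces $p\le d$. Suppose first that $p<d$. We may then assume $s=(2p-d)/(d-p)$. For $M\ge1$, take $g=Mf^{-s}$ in \eqref{domin}. This is allowed since $g^{p/d}f^{-\gamma}=M^{p/d}f^{-s}$. At the pairs not covered, $1/f<(m_l/M)^{1/s}$. As $\frac12+\frac1s=\frac1{2\gamma}$, this implies
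\[
t_l\sqrt{m_l}/f\le\bigl(\sqrt{m_l}/w_l\bigr)^{1/\gamma}\qquad\text{with }w_l=M^{\gamma/s}\,t_l^{-\gamma}.
\]
By \eqref{stop} with $M_0=0$, these pairs contribute at most $CM^{-\gamma/s}$ to $S$. We let $\tau\to0$ and then $M\to\infty$. Absolute continuity of $\mu$ was not used in this case.

If $p=d$, then $\gamma=1$, $1/f$ is bounded and $\mu$ is absolutely continuous. Take $g=M$ in \eqref{domin}. By \eqref{stop} with $w_l=1/t_l$ and $M_0=M$, the other pairs contribute at most $C\mu(m^*>M)$. This tends to zero as $M\to\infty$, because $m^*$ is finite Lebesgue almost everywhere.
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}

\begin{proof}[Proof of part (i)]
The integral $I_p(\mu)$ is finite. For $p\le d$ this holds because $\Omega$ is bounded. For $p>d$, condition \eqref{range} gives $s\ge2p/d-1>p/d-1$. By Proposition~\ref{small}(ii), it remains to prove \eqref{balance}.

If \eqref{balance} holds at one exponent, then it holds at all smaller ones. Moreover, \eqref{range} is satisfied by all exponents sufficiently close to $d/2$. So we may assume $p>d/2$.

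Let $\nu=\nu_{N,L}$ and $\Delta=\nu-\mu$, with $N\ge L^d$. As $\Delta$ is a conditional expectation of $\hat\mu_N-\mu$, the two bounds on $\Delta(A)$ in \eqref{moments} follow from the moments of the binomial distribution. At most $CN/L^d$ cubes of the grid meet $\Omega$, so also
\[
\E\|\Delta\|_\TV\le\sum_Q\sqrt{\mu(Q)/N}\le CL^{-d/2}.
\]

Write $\Omega$ as a finite union of sets $\Omega_i=T_i(B)$, with $T_i$ bi-Lipschitz, whose relative interiors cover $\Omega$. Since $\Omega$ is connected and $f>0$ almost everywhere on $\Omega$, the graph joining $i$ and $j$ when $\mu(\Omega_i\cap\Omega_j)>0$ is connected. Partition $\Omega$ into Borel sets $A_i\subset\Omega_i$. As $\sum_i\Delta(A_i)=0$, there is a flow $\zeta_{ij}=-\zeta_{ji}$ on a fixed spanning tree with $\sum_j\zeta_{ij}=\Delta(A_i)$, and it depends linearly on $(\Delta(A_i))_i$. Put
\[
\Delta^{(i)}=\Delta|_{A_i}-\sum_j\zeta_{ij}\,\mu(\,\cdot\,|\Omega_i\cap\Omega_j).
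\]
These measures add up to $\Delta$. Each $\Delta^{(i)}$ is carried by $\Omega_i$, has total mass zero, satisfies \eqref{moments}, and obeys $|\Delta^{(i)}|\le C(\mu+\nu)$.

For an admissible pair $(v,\sigma)$, the function $w=v+\sigma^p/2$ has $|\nabla w|\le(1+p/2)\sigma^{p-1}$, and
\[
\Delta(v)-\mu(\sigma^p)=\Delta(w)-\tfrac12(\mu+\nu)(\sigma^p)\le\sum_i\Bigl[\Delta^{(i)}(w)-c\int_{\Omega_i}\sigma^p\,\dd(\mu+|\Delta^{(i)}|)\Bigr].
\]
Pull back the $i$th summand to $B$ by $T_i$. This changes densities and Lipschitz constants by bounded factors only. So each summand is at most a variable $Y$ as in Proposition~\ref{cube}, with a fixed $\Lambda$. That proposition and Lemma~\ref{dual} give \eqref{balance}.
\end{proof}

\begin{proof}[Proof of part (ii)]
If \eqref{range} fails, then $a$ and $s$ are not both infinite. Choose disjoint Euclidean balls in $\Omega$ with centres $x_k$ and radii $2\delta_k$, where $\delta_k=c\,2^{-k}$ and $k\ge1$. Let $f$ be proportional to the function equal to
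\[
(k^2\delta_k^d)^{-1/a}\ \text{ on }\{|x-x_k|<\delta_k\},\qquad(k^2\delta_k^d)^{1/s}\ \text{ on }\{\delta_k\le|x-x_k|<2\delta_k\},
\]
and to $1$ on the rest of $\Omega$. Then $f\in L^a(\Omega)$ and $1/f\in L^s(\Omega)$. The masses of the $k$th inner ball and of the $k$th shell are
\[
u_k\asymp k^{-2/a}\,\delta_k^{d-d/a}\qquad\text{and}\qquad e_k\asymp k^{2/s}\,\delta_k^{d+d/s}.
\]
In particular, $u_k\to0$ and $u_k/e_k\to\infty$.

Let $N_k=\lceil u_k/e_k^2\rceil$. Then $N_ku_k\to\infty$. By the central limit theorem, the $\hat\mu_{N_k}$-mass of the inner ball exceeds $u_k+2e_k$ with a probability that has a positive limit. On this event, a mass of at least $e_k$ has to cross the whole shell. Hence, for large $k$,
\[
N_k^{p/d}\,V_{N_k,p}(\mu)^p\ge c\,u_k^{p/d}\,e_k^{1-2p/d}\,\delta_k^p\ge c\,k^{-C}\,\delta_k^{\,d-p/a-(2p-d)/s}.
\]
The exponent of $\delta_k$ is negative, so the right hand side tends to infinity.
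\end{proof}

\end{document}
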